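\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\D}{\mathrm D}
\newcommand{\dd}{\mathrm d}
\newcommand{\sd}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\sw}{\mathsf w}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}

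\title{The generalized KPZ equation on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the generalized Kardar--Parisi--Zhang equation is globally well-posed on $\R_+\times\R^n$, in every dimension and in the full subcritical regime. The noise is Gaussian and white in time, the coefficients are smooth and bounded, and the quadratic term is given by an arbitrary matrix. The solution has tails of order $\exp(-cM^{1+\alpha})$, where $\alpha-2$ is the regularity of the noise. On the torus, and for the generalized parabolic Anderson model on $\R^n$, the noise need not be white in time. The main step is an interior H\"older estimate that is only singly exponential in the oscillation of the solution.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
We study the generalized Kardar--Parisi--Zhang (gKPZ) equation
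\begin{equation}\label{eq:formal}
\LL\psi=S[\psi]:=b(\psi)+d(\psi)\cdot\nabla\psi+\nabla\psi\cdot g(\psi)\nabla\psi+h(\psi)\xi,\qquad\psi(0,\cdot)=\varpi,
\end{equation}
for $\psi:[0,\infty)\times\R^n\to\R$, where $\LL=\partial_t-\Delta$. The functions $b,h$, the vector $d$ and the matrix $g$ are smooth, and bounded together with all their derivatives. We impose no sign or isotropy on $g$, so in general there is no Cole--Hopf transform. Our hypothesis on the noise uses the parabolic balls and norms of Section~\ref{sec:notation}.

\begin{assumption}\label{ass:noise}
Let $\alpha\in(0,1)$ and let $\xi$ be a centred stationary Gaussian field on $\R^{1+n}$. Its covariance $\Cov$ agrees near the origin with an even distribution $\sC$ such that, for some $N_0$,
\begin{equation}\label{eq:cov}
|\langle\sC,\phi\rangle|\lesssim\mu^{n-2+2\alpha}\,\sw(z/\mu)\,\|\phi\|_{N_0,\mu}
\qquad\text{if }\mu\le1\text{ and }\operatorname{supp}\phi\subset B(z,\mu).
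\end{equation}
Here $\sw(t,x)=(1+|t|)^{-a_0}(1+|x|)^{-a_1}$, with $a_0\in[0,1)$, $a_1\in[0,n)$ and
\[
\sigma:=2a_0+a_1>\max(4-4\alpha,\,3-2\alpha).
\]
We call $\xi$ \emph{white in time} if its restrictions to disjoint open time intervals are independent.
\end{assumption}

\begin{remark}\label{rem:examples}
The main example is the noise of \cite{CF24}, on $\R^n$ or on the torus:
\begin{equation}\label{eq:bessel}
\Cov(t,x)=\boldsymbol\delta(t)\,(1-\Delta)^{1-n/2-\alpha}(x),\qquad 0\vee(\tfrac12-\tfrac n4)<\alpha<1.
\end{equation}
Near the origin, the spatial kernel tested against a bump of height one and width $\mu$ at $x$ is $O(\mu^n(\mu+|x|)^{2\alpha-2})$. So we may take $a_0$ close to $1$ and $a_1$ close to $(2-2\alpha)\wedge n$, and the condition on $\sigma$ is the lower bound on $\alpha$ in \eqref{eq:bessel}. For $\alpha=1$ this noise satisfies the assumption with every exponent below $1$. For $n=1$ and $\alpha\le1/4$ variances diverge, see \cite{Hai24}.

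The assumption also holds for covariance functions bounded by $|z|^{2\alpha-4}$ with $4-2\alpha<n+2$, and for spatial white noise in dimension $2$ (any $\alpha\in(\frac12,1)$) and $3$ ($\alpha=\frac12$).
\end{remark}

On the torus, \eqref{eq:formal} is locally well-posed by the theory of regularity structures \cite{Hai14,CH16,BHZ19,BCCH21}. Chandra and Ferdinand \cite{CF24} proved local well-posedness on the torus for the noise \eqref{eq:bessel} with the flow approach of Duch \cite{Duc21}.

Global results are more recent. For the generalized parabolic Anderson model (gPAM, the case $b=d=g=0$) on the torus, Chandra, Feltes and Weber \cite{CFW24} treated noises of regularity slightly below $-1$. Esquivel and Schwarzfischer \cite{ES26} reached the full subcritical regime by a comparison argument. Sauer and Steele \cite{SS26} then proved pathwise global existence for gKPZ on the circle, for reflection symmetric models and H\"older data. Their continuation criterion relies on an integrating factor. See also \cite{BGN24} for space-time white noise on the circle.

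Less is known in infinite volume. Linear equations are treated in \cite{HL18,FMM26}, and the KPZ equation on the line in \cite{PR19,ZZZ22}. Shen, Zhu and Zhu \cite{SZZ26} solved gPAM on $\R^2$, pathwise and under mild smoothness assumptions on $h$, for noises of regularity $-1-\kappa$ with $\kappa<\sqrt5-2$. In this paper we treat the full equation \eqref{eq:formal} on $\R^n$, for all $n$ and all the exponents in \eqref{eq:bessel}.

\subsection{Main results}
Let $\rho\in C_c^\infty(B(0,1))$ have integral one, and put $\rho_\eps=\eps^{-n-2}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$. Let $S_\eps$ be $S$ with $\xi_\eps$ in place of $\xi$. The regularized equation is
\begin{equation}\label{eq:reg}
\LL\psi_\eps=S_\eps[\psi_\eps]+\mathfrak c_\eps(\psi_\eps,\nabla\psi_\eps),\qquad\psi_\eps(0,\cdot)=\varpi_\eps.
\end{equation}
The counterterm $\mathfrak c_\eps$ is given in \eqref{eq:counterterm}. It is deterministic, local, affine in the gradient, and independent of the initial data. A solution is \emph{subquadratic} if $\sup_{t\le T,|x|\le R}|\psi_\eps|=o(R^2)$ as $R\to\infty$, for every $T$.

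\begin{assumption}\label{ass:data}
Let $\eta\in(0,\alpha)$. The deterministic data $\varpi_\eps$ converge to $\varpi$ in $C^\eta_{\rm loc}(\R^n)$. There is a nondecreasing function $M_R\ge1$, with $M_R=o(\log R)$ as $R\to\infty$, such that for all $\eps$, $|x|\le R$ and $y\in\R^n$,
\[
|\varpi_\eps(x)-\varpi_\eps(y)|\le M_R\,(1\wedge|x-y|^\eta)+M_R^{1/2}|x-y|.
\]
\end{assumption}

This allows periodic H\"older functions and Lipschitz functions of linear growth. For $n=1$ and $\eta<1/2$ it also allows almost every Brownian path, with $M_R$ of order $(\log R)^{2/3}$.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:noise} and~\ref{ass:data} hold, and let $\xi$ be white in time.
\begin{enumerate}
\item For every small $\eps>0$, almost surely, \eqref{eq:reg} has exactly one subquadratic solution $\psi_\eps$ on $[0,\infty)\times\R^n$.
\item As $\eps\downarrow0$, $\psi_\eps$ converges in probability in the parabolic H\"older space $C^\eta([0,T]\times B_R)$, for all $T$ and $R$. The limit $\psi$ depends neither on $\rho$ nor on the approximation of $\varpi$.
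\item For every $T$ there are $C,c>0$ such that, for all $R$, $|x_0|\le R$ and $M\ge M_R$,
\begin{equation}\label{eq:tail}
\PP\Big(\sup_{t\le T,\ |x-x_0|\le1}|\psi(t,x)-\varpi(x_0)|>CM\Big)\le Ce^{-cM^{1+\alpha}}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:general}
Let Assumptions~\ref{ass:noise} and~\ref{ass:data} hold, with $\xi$ not necessarily white in time. Suppose that $g=0$, or that $\xi$ and the $\varpi_\eps$ are $\Z^n$-periodic. Then statements 1 and 2 of Theorem~\ref{thm:main} hold.
\end{theorem}

Both theorems are proved in Section~\ref{sec:convergence}, by combining the stability estimate of Lemma~\ref{lem:stability}, the H\"older estimate of Corollary~\ref{cor:holder} and the growth bound of Proposition~\ref{prop:growth}. The stochastic estimates are proved in Section~\ref{sec:proba}. Apart from Gaussian hypercontractivity and the classical facts listed in Appendix~\ref{app}, the paper is self-contained.

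\begin{remark}
For bounded $\varpi$ and bounded $M_R$, \eqref{eq:tail} and the Borel--Cantelli lemma give $\sup_{t\le T,|x|\le R}|\psi|=O((\log R)^{1/(1+\alpha)})$ almost surely. For $\alpha=1/2$ this is $(\log R)^{2/3}$, which is the true order for the Cole--Hopf solution of the KPZ equation \cite{CJK13}.
\end{remark}

\begin{remark}
On the torus, smooth unbounded coefficients can be truncated outside an interval. This does not change \eqref{eq:reg} while the solution stays in that interval. Theorem~\ref{thm:general} therefore gives a local solution as in \cite{CF24}, for H\"older data of any positive exponent, and shows that it can only cease to exist if its supremum norm explodes.
\end{remark}

\begin{remark}
One case remains open: $g\ne0$ on the whole space, with a noise that is not white in time. There our arguments give statement 1 of Theorem~\ref{thm:main} and tightness of $(\psi_\eps)$, but not uniqueness of the limit.
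\end{remark}

\subsection{The flow approach in infinite volume}
Suppose that two solutions are H\"older continuous below a scale $\lambda$ on $[0,T]\times B_R$. We show that their difference grows by a factor at most $e^{CT/\lambda^2}$, while the influence of the boundary on $B_{R/2}$ is damped by $e^{-cR/\lambda}$. The solution is therefore determined locally as soon as $\lambda^{-1}\ll R$.

Next we show that $\lambda^{-1}$ is at most $e^{CM}$, up to powers of $\log R$, where $M$ bounds the oscillation of the solution on unit balls. The exponential cannot be avoided. Indeed, $\operatorname{arsinh}(e^Mx_1)$ solves $\LL u=\tanh(u)|\nabla u|^2$, has oscillation of order $M$ on the unit ball, and varies at scale $e^{-M}$.

We thus need $M=o(\log R)$. A bound in terms of the size of the enhanced noise on $B_R$ only gives about $(\log R)^{1/\alpha}$, which is too large. Instead we count the time steps that a barrier needs, and use independence in time to show that short steps are rare. This gives $(\log R)^{1/(1+\alpha)}$, which is small enough for every $\alpha>0$.

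Several ingredients come from earlier work. The flow equation and its use for stochastic estimates are due to Duch \cite{Duc21}. The truncated flow with a remainder comes from \cite{DGR23}, and the coordinates given by elementary differentials from \cite{CF24}; we index them by trees, as in \cite{CF24b,BM25}. Our kernels are compactly supported, so the flow yields interior estimates, in the spirit of \cite{OSSW21}, and no non-stationary force is needed. The iteration of barriers is the idea of \cite{ES26}, used here with cones instead of constants. The step count is related to the greedy partitions of \cite{CLL13}, and the weighted stability estimate to \cite{HL18}. The H\"older estimate uses the classical exponential substitution \cite{LSU68} and Schoen's point selection \cite{Sch84}.

\subsection{Notations}\label{sec:notation}
For $z=(t,x)$ we write $|z|=\max(|t|^{1/2},|x|)$ and $z/\mu=(t/\mu^2,x/\mu)$. We denote by $B(z,\mu)$ the closed parabolic ball, by $B_r(x)$ the closed Euclidean ball, and put $B_r=B_r(0)$. In the order $|l|$ of a derivative $\partial^l$, time counts twice. For a smooth function $\Phi$ of one or several space-time variables, and a distribution $f$ on $\R^{1+n}$, let
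\[
\|\Phi\|_{N,\mu}=\max_{|l|\le N}\mu^{|l|}\|\partial^l\Phi\|_\infty,\qquad
\|f\|_{\mu,z}=\mu^{-n-2}\sup\big\{|\langle f,\phi\rangle|:\operatorname{supp}\phi\subset B(z,\mu),\ \|\phi\|_{N,\mu}\le1\big\}.
\]
The integer $N$ in the second norm is fixed in Theorem~\ref{thm:sto}. A partition of unity gives
\begin{equation}\label{eq:cover}
\|f\|_{\mu,z}\lesssim\sup_{z'\in B(z,2\mu)}\|f\|_{\nu,z'}\qquad(\nu\le\mu).
\end{equation}
For a function on a convex set $D$ in space or space-time we put
\[
[u]_{\lambda,D}=\sup\big\{|u(z)-u(z')|\,(\lambda/|z-z'|)^\eta:\ z,z'\in D,\ 0<|z-z'|\le\lambda\big\}.
\]
Thus $[u]_{\mu,D}\le(\mu/\lambda)^\eta[u]_{\lambda,D}$ for $\mu\le\lambda$. A solution on a cylinder $[t_0,t_1]\times B$ is continuous there, and smooth away from the parabolic boundary.

We fix an integer $\Gamma\ge6+4/\eta$ and an exponent $\beta\in(\eta,\alpha)$ so close to $\alpha$ that
\begin{equation}\label{eq:beta}
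\sigma>\max(4-4\beta,\,3-2\beta),\qquad\text{and}\qquad1,2\notin[\beta m,\alpha m)\ \text{ for all integers }m\ge1.
\end{equation}
Constants may depend on these parameters, on the coefficients, on the law of $\xi$, on $\rho$ and on a time horizon $T$. They do not depend on $\eps$ unless we say so.

\section{Setting up the flow approach}
\subsection{The effective scale}
Let $G$ be the heat kernel and let $\theta\in C_c^\infty(B(0,1))$ equal one near the origin. Put
\[
K_\mu=\theta(\cdot/\mu)G,\qquad\dot K_\mu=\partial_\mu K_\mu,\qquad J_\mu=\boldsymbol\delta-\LL K_\mu.
\]
The kernels $\dot K_\mu=\mu^{-n-1}\dot K_1(\cdot/\mu)$ and $J_\mu=\mu^{-n-2}J_1(\cdot/\mu)$ are smooth and supported in $B(0,\mu)$, and $\int J_\mu=1$. The \emph{effective field} of a smooth function $u$ is its mollification $u_\mu=J_\mu*u$. It satisfies
\begin{equation}\label{eq:umu}
\partial_\mu u_\mu=-\dot K_\mu*\LL u.
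\end{equation}

\subsection{Coordinates and the approximate flow}
\begin{definition}
A \emph{tree} $\tau$ is a rooted tree on $\{1,\dots,k_\tau\}$, with root denoted by $o$. Each vertex is a \emph{noise} or a \emph{drift}. Each edge $e=(v,v')$, from a parent $v$ to a child $v'$, has a label $j(e)\in\{0,\dots,n\}$. We put $\nabla_e=\mathrm{Id}$, $|e|=0$ if $j(e)=0$, and $\nabla_e=\partial_{x_{j(e)}}$, $|e|=1$ otherwise. The sum of $|e|$ over the edges leaving a vertex must be $0$ at a noise and at most $2$ at a drift. Let $m_\tau$ be the number of noises and
\[
p_\tau=2(k_\tau-m_\tau)-\textstyle\sum_e|e|\ \ge0.
\]
\end{definition}

Since there are $k_\tau-1$ edges,
\begin{equation}\label{eq:count}
2m_\tau+p_\tau\ge k_\tau+1.
\end{equation}
Removing an edge $e$ leaves a tree $\tau_e^-$ containing the root and a tree $\tau_e^+$, and $p_{\tau_e^-}+p_{\tau_e^+}=p_\tau+|e|$.

For $y_0\in\R$ and $y\in\R^n$, let $f_v(y_0,y)=h(y_0)$ if $v$ is a noise, and $f_v(y_0,y)=b(y_0)+d(y_0)\cdot y+y\cdot g(y_0)y$ if $v$ is a drift. The elementary differential of $\tau$ is
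\[
\Upsilon^\tau[\varphi](z_1,\dots,z_{k_\tau})=\prod_v\chi(x_v)\Big(\prod_{e=(v,\cdot)}\partial_{y_{j(e)}}\Big)f_v\big(\varphi(z_v),\nabla\varphi(z_v)\big).
\]
It is a polynomial of degree at most $p_\tau$ in the gradients. Here $\chi\equiv1$ unless stated otherwise. To build barriers we also allow a compactly supported spatial cutoff $\chi$ whose derivatives are bounded by fixed constants.

Consider the monomials $X^0=1$ and $X^{(v,i)}=(x_v-x_o)_i$ for $v\ne o$, of degrees $|l|=0$ and $1$. The dual derivatives are $\partial^0=\mathrm{Id}$ and $\partial^{(v,i)}=\partial/\partial x_{v,i}$. We call $l$ \emph{relevant} for $\tau$ if
\[
k_\tau\ge2\qquad\text{and}\qquad\alpha m_\tau+p_\tau+|l|\le2.
\]
By \eqref{eq:count} this forces $m_\tau\ge1$, $p_\tau+|l|\le1$ and $k_\tau\le4/\alpha\le\Gamma$.

\begin{definition}
The \emph{force coefficients} are distributions $\xi^\tau_\mu$ on $(\R^{1+n})^{k_\tau}$, which also depend on $\eps$. At $\mu=0$ we take $\xi_0^\tau=\xi_\eps$ for a single noise, $\xi^\tau_0=1$ for a single drift, and
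\begin{equation}\label{eq:init}
\langle\xi_0^\tau,\Phi\rangle=\sum_{l\text{ relevant}}c_\eps^{\tau,l}\int\partial^l\Phi(z,\dots,z)\,\dd z\qquad(k_\tau\ge2).
\end{equation}
The constants $c^{\tau,l}_\eps$ are chosen in Section~\ref{sec:diagrams}, and are invariant under relabelling of the vertices. For $\mu>0$ we sum over all sets $E$ of edges:
\begin{equation}\label{eq:explicit}
\xi_\mu^\tau=\sum_E\ \prod_{e=(v,v')\in E}\nabla_eK_\mu(z_v-z_{v'})\bigotimes_{\tau'\text{ component of }\tau\setminus E}\xi_0^{\tau'}.
\end{equation}
\end{definition}

To evaluate \eqref{eq:explicit} on a smooth function, one starts at the leaves and convolves smooth functions with the integrable kernels $\nabla_eK_\mu$. For fixed $\eps$ this produces a smooth function of the root variable, whose derivatives are continuous in $\mu\ge0$. On the support of $\xi^\tau_\mu$ all vertices lie within distance $(k_\tau-1)\mu$ of the root. Differentiating \eqref{eq:explicit} gives the flow equation
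\begin{equation}\label{eq:flow}
\partial_\mu\xi^\tau_\mu=\sum_{e=(v,v')}\nabla_e\dot K_\mu(z_v-z_{v'})\ \xi_\mu^{\tau_e^-}\otimes\xi_\mu^{\tau_e^+}.
\end{equation}
We also use the \emph{noiseless} family, obtained by setting $\xi^\tau_\mu=0$ whenever $m_\tau\ge1$. It solves \eqref{eq:flow} as well.

Define $F^\tau_\mu[\varphi]$ by $\langle F_\mu^\tau[\varphi],\phi\rangle=\langle\xi^\tau_\mu,\phi(z_o)\Upsilon^\tau[\varphi]\rangle/k_\tau!$. The \emph{effective force} is $F_\mu=\sum_{k_\tau\le\Gamma}F^\tau_\mu$. Wherever $\chi=1$ we have $F_0=S_\eps+\mathfrak c_\eps$, with
\begin{equation}\label{eq:counterterm}
\mathfrak c_\eps(\varphi,\nabla\varphi)(z)=\sum_\tau\ \sum_{l\text{ relevant}}\frac{c_\eps^{\tau,l}}{k_\tau!}\,\partial^l\Upsilon^\tau[\varphi](z,\dots,z).
\end{equation}
Since $p_\tau+|l|\le1$, this is an affine function of $\nabla\varphi(z)$, whose coefficients are $C_b^\infty$ functions of $\varphi(z)$. From now on, a \emph{solution} means a solution of $\LL u=F_0[u]$.

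The derivative $\D F^\tau_\mu[\varphi]$ in the direction $\dot K_\mu*F^{\tau'}_\mu[\varphi]$ grafts $\tau'$ onto each vertex of $\tau$, with each edge label. Grafts that violate the constraint on labels have a vanishing elementary differential. There are $\binom{k_\tau+k_{\tau'}}{k_\tau}$ ways to distribute the vertex names, so \eqref{eq:flow} gives
\[
\partial_\mu F_\mu[\varphi]=\D F_\mu[\varphi]\big(\dot K_\mu*F_\mu[\varphi]\big)-H_\mu[\varphi],\qquad
H_\mu[\varphi]:=\sum_{\substack{k_\tau,k_{\tau'}\le\Gamma\\k_\tau+k_{\tau'}>\Gamma}}\D F^\tau_\mu[\varphi]\big(\dot K_\mu*F^{\tau'}_\mu[\varphi]\big).
\]
For a solution $u$, define the remainder $\RR_\mu=\LL u-F_\mu[u_\mu]$. By \eqref{eq:umu},
\begin{equation}\label{eq:remainder}
\partial_\mu\RR_\mu=\D F_\mu[u_\mu](\dot K_\mu*\RR_\mu)+H_\mu[u_\mu],\qquad\RR_0=0.
\end{equation}

\subsection{Norms for stochastic objects}
We define $\|\xi^\tau_\mu\|_{\mu,z}$ as in Section~\ref{sec:notation}, imposing the support condition on the root variable only. For two families $\xi^\tau,\tilde\xi^\tau$ and a set $D\subset\R^{1+n}$, put
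\begin{align*}
Z(\lambda,D)&=1+\sup\big(\mu^{2-p_\tau-\beta m_\tau}\|\xi^\tau_\mu\|_{\mu,z}\big)^{1/m_\tau},\\
V(\lambda,D)&=\sup\mu^{2-p_\tau-\beta m_\tau}\|\xi^\tau_\mu-\tilde\xi^\tau_\mu\|_{\mu,z}.
\end{align*}
The suprema run over $\mu\le\lambda$, $z\in D$ and the trees with $k_\tau\le\Gamma$ and $m_\tau\ge1$. We write $\tilde Z$ for the size of the second family. Note that $Z(\lambda,D)$ only depends on $\xi$ within distance $\Gamma\lambda+\eps$ of $D$. The next theorem is proved in Section~\ref{sec:proba}.

\begin{theorem}\label{thm:sto}
There are $N$, $\mu_0\in(0,1/4]$ and $\kappa>0$ such that the following holds for $\eps,\eps',\lambda\le\mu_0$ and all $z$. If $m_\tau=0$ and $k_\tau\le\Gamma$, then $\|\xi^\tau_\lambda\|_{\lambda,z}\lesssim\lambda^{p_\tau-2}$. For $y\ge0$,
\begin{equation}\label{eq:Ztail}
\PP\big(\lambda^\beta Z(\lambda,B(z,\lambda))>C\lambda^\beta+y\big)\le C\exp(-cy^2\lambda^{-2\alpha}).
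\end{equation}
For the families built from $\xi_\eps$ and $\xi_{\eps'}$, possibly with different mollifiers, and for bounded $D$, we have $\E\,V(\mu_0,D)\lesssim_D(\eps\vee\eps')^\kappa$.
\end{theorem}

In what follows $\eps$ and all the scales at which $Z$ is evaluated are at most $\mu_0$. The next proposition is the only information on the force that the deterministic analysis uses.

\begin{proposition}\label{prop:force}
There are $c_0\ge1$ and $\delta_0\in(0,1)$ with the following property. Let $u$ be a smooth solution on $D=B(z_0,c_0\lambda)$, and let $Z=Z(\lambda,D)$. If $[u]_{\lambda,D}+Z\lambda^\beta\le\delta_0$, then
\begin{equation}\label{eq:force}
\|\LL u\|_{\lambda,z_0}\lesssim\lambda^{-2}\big([u]_{\lambda,D}^2+Z\lambda^\beta\big).
\end{equation}
If $\tilde u$ is a smooth solution for a second family, and $\delta:=[u]_{\lambda,D}+[\tilde u]_{\lambda,D}+(Z+\tilde Z)\lambda^\beta\le\delta_0$, then
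\begin{equation}\label{eq:forcediff}
\|\LL(u-\tilde u)\|_{\lambda,z_0}\lesssim\lambda^{-2}\big(\delta\,\|u-\tilde u\|_{L^\infty(D)}+V(\lambda,D)\lambda^\beta\big).
\end{equation}
With a cutoff $\chi$, points at distance more than $1$ from its support may be omitted in $Z$.
\end{proposition}

\begin{proof}
For \eqref{eq:force}, let $\delta=[u]_{\lambda,D}+Z\lambda^\beta$. In both cases put $\delta_\nu=\delta(\nu/\lambda)^\eta$, so that $\nu\le Z\nu^\beta\le\delta_\nu$ for $\nu\le\lambda$. With $c_1=2\Gamma+4$, every quantity below that is measured in $\|\cdot\|_{\nu,z}$ only involves $u$ on $B(z,c_1\nu)$.

\emph{Power counting.} Near $z$ we have $\|u_\nu-u_\nu(z)\|_{N+1,\nu}\lesssim\delta_\nu$. Hence $\|\Upsilon^\tau[u_\nu]\|_{N,\nu}\lesssim(\delta_\nu/\nu)^{p_\tau}$. A derivative in a direction $w$ replaces at most one factor $\delta_\nu$, by $\|w\|_{N+1,\nu}$. Therefore, for $i\le2$,
\begin{equation}\label{eq:power}
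\|\D^iF^\tau_\nu[u_\nu](w_1,\dots,w_i)\|_{\nu,z}\lesssim\nu^{-2}(Z\nu^\beta)^{m_\tau}\delta_\nu^{(p_\tau-i)_+}\prod_j\|w_j\|_{N+1,\nu}.
\end{equation}
The same bound holds at convex combinations of $u_\nu$ and $\tilde u_\nu$. If $\xi^\tau_\nu$ is replaced by $\xi^\tau_\nu-\tilde\xi^\tau_\nu$, then $(Z\nu^\beta)^{m_\tau}$ is replaced by $V\nu^\beta\delta_\nu^{m_\tau-1}$. All these terms vanish if $B(z,\nu)$ does not meet the support of $\chi$.

Near $z$ we also have $\|\dot K_\nu*f\|_{N+1,\nu}\lesssim\nu\sup_{z'}\|f\|_{\nu,z'}$, where $z'$ ranges over $B(z,c_1\nu)$. By \eqref{eq:count}, $m_\tau+p_\tau\ge(k_\tau+1)/2$, and $p_\tau\ge2$ if $m_\tau=0$. So \eqref{eq:power} gives
\begin{align}
\|F_\nu[u_\nu]\|_{\nu,z}&\lesssim\nu^{-2}(Z\nu^\beta+\delta_\nu^2),\label{eq:Fa}\\
\|\D F_\nu[u_\nu](\dot K_\nu*f)\|_{\nu,z}&\lesssim\nu^{-1}\delta_\nu\sup\nolimits_{z'}\|f\|_{\nu,z'},\label{eq:Fb}\\
\|H_\nu[u_\nu]\|_{\nu,z}&\lesssim\nu^{-3}\delta_\nu^{\Gamma/2}.\label{eq:Fc}
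\end{align}
Let $W=\|u-\tilde u\|_{L^\infty(D)}$ and $W'=W+V\lambda^\beta$. For the differences between the objects built from $u$ and from $\tilde u$, the bound \eqref{eq:Fa} becomes $\nu^{-2}(\delta_\nu W+V\nu^\beta)$, and in \eqref{eq:Fb} and \eqref{eq:Fc} one factor $\delta_\nu$ is replaced by $W'$. By the choice of $\Gamma$,
\begin{equation}\label{eq:Gamma}
\nu^{-3}\delta_\nu^{\Gamma/2-1}\le\nu^{-1}\lambda^{-2}\delta_\nu^2.
\end{equation}

\emph{The remainder.} Let $c_0=4c_1+4$ and $\sd(z)=c_0\lambda-|z-z_0|$. Call $(z,\mu)$ admissible if $0<\mu\le\sd(z)/c_0$. Let $X$ be the supremum of $\sd(z)^2\|\RR_\mu\|_{\mu,z}$ over admissible pairs. It is finite because $u$ and $\xi_\eps$ are smooth.

Fix an admissible pair $(z,\mu)$. We integrate \eqref{eq:remainder} over $\nu\in(0,\mu)$ and apply \eqref{eq:cover}, \eqref{eq:Fb} and \eqref{eq:Fc}. This involves $\|\RR_\nu\|_{\nu,z'}$ at points with $|z'-z|\le(2+c_1)\mu$. For these, $\sd(z')\ge\sd(z)/2$ and $B(z',c_1\nu)\subset D$. If $(z',\nu)$ is admissible, the norm is at most $4X\sd(z)^{-2}$. If not, then $\nu\gtrsim\sd(z)$, and we use the definition of $\RR_\nu$:
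\begin{equation}\label{eq:trivial}
\|\RR_\nu\|_{\nu,z'}\le\|\LL u\|_{\nu,z'}+\|F_\nu[u_\nu]\|_{\nu,z'}\lesssim\nu^{-2}\delta_\nu\lesssim\sd(z)^{-2}\delta_\nu.
\end{equation}
With \eqref{eq:Gamma} and $\sd(z)\lesssim\lambda$, we obtain
\[
\sd(z)^2\|\RR_\mu\|_{\mu,z}\lesssim\int_0^\mu\delta_\nu(X+\delta)\,\frac{\dd\nu}\nu\lesssim\delta_\mu(X+\delta).
\]
For small $\delta_0$ this gives $X\lesssim\delta^2$, and then $\|\RR_\mu\|_{\mu,z}\lesssim\delta\,\delta_\mu\,\sd(z)^{-2}$. The pair $(z_0,\lambda)$ is admissible, so \eqref{eq:force} follows from \eqref{eq:Fa}.

\emph{The difference.} Let $Y$ be defined like $X$, with $\RR-\tilde\RR$ in place of $\RR$. Subtracting the two equations \eqref{eq:remainder},
\[
\partial_\nu(\RR-\tilde\RR)=\D F\,\big(\dot K*(\RR-\tilde\RR)\big)+(\D F-\D\tilde F)(\dot K*\tilde\RR)+(H-\tilde H).
\]
At all the points $z'$ above, admissible or not, we have shown that $\|\tilde\RR_\nu\|_{\nu,z'}\lesssim\delta_\nu\sd(z)^{-2}$. At the non-admissible ones, $\|\RR_\nu-\tilde\RR_\nu\|_{\nu,z'}\lesssim W'\sd(z)^{-2}$, as in \eqref{eq:trivial}. So each of the three terms is $O(\nu^{-1}\delta_\nu(Y+W')\sd(z)^{-2})$. Integration gives $Y\lesssim\delta(Y+W')$, hence $Y\lesssim\delta W'$. Adding the bound on $F_\lambda[u_\lambda]-\tilde F_\lambda[\tilde u_\lambda]$ proves \eqref{eq:forcediff}.
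\end{proof}

\section{Deterministic analysis}
We use the following Schauder estimate, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:schauder}
Let $c\in(0,1)$, and let $w$ be bounded and continuous on $[t_0,t_1]\times\R^n$ and smooth inside. Suppose that $\|\LL w\|_{\mu,z}\le A\mu^{\eta-2}$ whenever $z=(t,x)$ and $\mu\le c\min(t-t_0,t_1-t)^{1/2}$. Then $v=w-e^{(t-t_0)\Delta}w(t_0)$ satisfies $|v(z)-v(z')|\lesssim_cA|z-z'|^\eta$. In particular, $|v|\lesssim_cA(t_1-t_0)^{\eta/2}$.
\end{lemma}

To localize it, note that $\LL(\zeta w)=\zeta\LL w-2\nabla\cdot(w\nabla\zeta)+w(\partial_t+\Delta)\zeta$. So if $\|\zeta\|_{N+2,\lambda}\lesssim1$ and $\mu\le\lambda$,
\begin{equation}\label{eq:cutoff}
\|\LL(\zeta w)\|_{\mu,z}\lesssim\|\LL w\|_{\mu,z}+\mu^{-2}(\mu/\lambda)^\eta\|w\|_{L^\infty(B(z,\mu))}.
\end{equation}

\subsection{Barriers and stability}
\begin{lemma}\label{lem:short}
There are $\delta_1>0$ and $C_1\ge1$ with the following property. Suppose that $\chi$ has compact support, or that the family is noiseless. Let $v$ be the $C^\infty_b$ solution on $D=[t_0,t_0+\lambda^2]\times\R^n$ with initial value $v_0\in C_b^\infty$. Let $Z=Z(\lambda,D)$, omitting the points at distance more than $1$ from the support of $\chi$. If $\mathsf e:=[v_0]_{\lambda,\R^n}+Z\lambda^\beta\le\delta_1$, then $[v]_{\lambda,D}\le C_1\mathsf e$.
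\end{lemma}

\begin{proof}
The solution exists by Lemma~\ref{lem:classical}. It is Lipschitz, so $a(t)=[v]_{\lambda,[t_0,t]\times\R^n}$ is continuous in $t$. As long as $a(t)+Z\lambda^\beta\le\delta_0$, \eqref{eq:force} gives
\[
\|\LL v\|_{\mu,z}\lesssim\mu^{-2}(\mu/\lambda)^\eta\big(a(t)^2+Z\lambda^\beta\big)
\]
whenever $B(z,c_0\mu)\subset[t_0,t]\times\R^n$. Lemma~\ref{lem:schauder} then gives $a(t)\le C(\mathsf e+a(t)^2)$. Since $a(t_0)\le\mathsf e$, the claim follows by continuity if $\delta_1$ is small.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $I=[t_0,t_0+\lambda^2]$, let $u$ be a solution on $Q=I\times B_r(x_0)$, and let $\varphi$ be a function on $B_r(x_0)$ with
\[
\mathsf e:=[\varphi]_{\lambda,B_r(x_0)}+Z\big(\lambda,I\times B_{r+3}(x_0)\big)\lambda^\beta\le\delta_1.
\]
If $u\le\varphi$ on the parabolic boundary of $Q$, then $u\le\varphi+2C_1\mathsf e$ on $Q$. Likewise, $u\ge\varphi$ on the parabolic boundary implies $u\ge\varphi-2C_1\mathsf e$.
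\end{lemma}

\begin{proof}
Extend $\varphi$ to $\R^n$ by the nearest point projection onto the ball. This does not increase its seminorm, and by mollification and a limit we may assume $\varphi\in C_b^\infty$. Take $\chi=1$ on $B_{r+1}(x_0)$, with support in $B_{r+2}(x_0)$. Let $v$ solve the cutoff equation with initial value $\varphi+C_1\mathsf e$. By Lemma~\ref{lem:short}, $\varphi\le v\le\varphi+2C_1\mathsf e$. On $Q$, the functions $u$ and $v$ solve the same equation, so $u\le v$ by the comparison principle. The lower bound is symmetric.
\end{proof}

\begin{lemma}\label{lem:stability}
Let $u,\tilde u$ be solutions on $Q=[t_0,t_1]\times B_r(x_0)$ for two families, and evaluate $Z,\tilde Z,V$ at $(\lambda,Q)$. If $[u]_{\lambda,Q}+[\tilde u]_{\lambda,Q}+(Z+\tilde Z)\lambda^\beta\le\delta_0$, then $w=u-\tilde u$ satisfies on $Q$
\[
|w(t,x)|\le Ce^{C(t-t_0)/\lambda^2}\Big(\|w(t_0)\|_\infty+V\lambda^\beta+e^{-c(r-|x-x_0|)/\lambda}\|w\|_{L^\infty(Q)}\Big).
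\]
\end{lemma}

\begin{proof}
Split $[t_0,t_1]$ into consecutive intervals $I_k=[s_k,s_{k+1}]$ of length $\vartheta\lambda^2$, the last one possibly shorter. Let $B_{2\lambda}(x)\subset B_r(x_0)$, and take a spatial cutoff $0\le\zeta\le1$ supported in $B_\lambda(x)$, with $\zeta(x)=1$. Apply Lemma~\ref{lem:schauder} to $\zeta w$, using \eqref{eq:forcediff} and \eqref{eq:cutoff}. We get
\[
\sup_{I_k}|w(\cdot,x)|\le\sup_{B_\lambda(x)}|w(s_k,\cdot)|+C\vartheta^{\eta/2}\Big(\sup_{I_k\times B_{2\lambda}(x)}|w|+V\lambda^\beta\Big).
\]
Fix $\vartheta\le1$ so that $C\vartheta^{\eta/2}\le1/8$. Consider the weight
\[
\omega(x)=\|w(t_0)\|_\infty+V\lambda^\beta+2^{1-(r-|x-x_0|)/(2\lambda)}\|w\|_{L^\infty(Q)}.
\]
It changes by a factor at most $2$ over a distance $2\lambda$, and it dominates $|w|$ within distance $2\lambda$ of the lateral boundary. Let $A_k=1\vee\sup_{I_k\times B_r(x_0)}|w|/\omega$ and $A_{-1}=1$. Then $A_k\le2A_{k-1}+A_k/4+1/8$, so $A_k\le3A_{k-1}$.
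\end{proof}

\subsection{The H\"older estimate}
Let $\sg$ be the supremum of the operator norm of $g$.

\begin{proposition}\label{prop:holder}
Let $u$ be a smooth solution on $B(z_0,2r)$ with oscillation at most $M$. Let $Z=Z(r,B(z_0,2r))$ and $\Theta=(2+M+Z)e^{\sg M}$. Then
\[
[u]_{r,B(z_0,r)}\le C\Theta^C(M+Zr^\beta).
\]
\end{proposition}

\begin{proof}
Let $\delta=\min(\delta_*,M+Zr^\beta)$, where $\delta_*$ is a small constant. Then $M+Zr^\beta\lesssim\Theta\delta$. For $z$ in the interior of $B(z_0,2r)$, put
\[
\sd(z)=2r-|z-z_0|,\qquad\ell(z)=\sup\big\{\lambda\le\sd(z)/2:\ [u]_{\lambda,B(z,\lambda)}\le\delta\big\}.
\]
Since $u$ is Lipschitz, $q=\sup_z\sd(z)/\ell(z)$ is finite. Treating distances below and above $r/(2q)$ separately gives $[u]_{r,B(z_0,r)}\le2q(\delta+M)$. It remains to prove $q\le C\Theta^C$. We suppose that $q$ exceeds a large multiple of a large power of $\Theta$, and derive a contradiction.

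\emph{Step 1: choice of a point.} Pick $z_1=(t_1,x_1)$ with $\sd(z_1)/\ell(z_1)\ge q/2$, and let $\lambda=\ell(z_1)/5$. Then $\lambda\le r/q$ and $q\lambda\le\sd(z_1)/2$. For $z\in B(z_1,q\lambda)$ we have $\ell(z)\ge\sd(z_1)/(2q)>\lambda$. Hence
\begin{equation}\label{eq:picked}
[u]_{\lambda,B(z_1,q\lambda)}\le\delta,\qquad Z\lambda^\beta\le C\Theta q^{-\beta}\delta\le\delta.
\end{equation}
Let $t_*=t_1+(20\lambda)^2$ and $Q_\varrho=[t_*-\varrho^2,t_*]\times B_\varrho(x_1)$, and let $\omega(\varrho)$ be the oscillation of $u$ on $Q_\varrho$. We consider $40\lambda\le\varrho\le q\lambda/8$, so that $Q_{4\varrho}\subset B(z_1,q\lambda)$.

\emph{Step 2: one time step.} Put
\[
\sg'=\sg+\frac1{1+M},\qquad\Psi(y)=\frac{1-e^{-\sg'y}}{\sg'},\qquad\underline u=\min_{Q_{4\varrho}}u,\qquad f=\Psi(u-\underline u).
\]
Let $P_s$ be the Dirichlet heat semigroup of $B_{2\varrho}(x_1)$. We claim that for $s\le\lambda^2$ and $t_*-4\varrho^2\le t<t+s\le t_*$,
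\begin{equation}\label{eq:onestep}
f(t+s)\ge P_sf(t)-C\delta\,\mathsf e\quad\text{on }B_{2\varrho}(x_1),\qquad\mathsf e:=\Theta^\Gamma q^{-\beta}+e^{-c\varrho/\lambda}.
\end{equation}
Choose a smooth $1$-Lipschitz map $\pi:\R^n\to B_{4\varrho}(x_1)$ with bounded derivatives, equal to the identity on $B_{3\varrho}(x_1)$. Let $v$ solve the noiseless equation from time $t$, with initial value $u(t,\pi(\cdot))\ge\underline u$. By Lemma~\ref{lem:short}, $[v]_\lambda\le2C_1\delta$. So $v\ge\underline u-1$, and $|u-v|\lesssim\delta$ on $[t,t+s]\times B_{3\varrho}(x_1)$. For small $\delta_*$, Lemma~\ref{lem:stability} applies on this cylinder, with $V\le Z^\Gamma$. With \eqref{eq:picked} it gives
\[
|u-v|(t+s)\lesssim\delta\,\mathsf e\qquad\text{on }B_{2\varrho}(x_1).
\]
By Young's inequality, $|\LL v|\le\sg'|\nabla v|^2+C(1+M)$. Since $\Psi''=-\sg'\Psi'$, and $0<\Psi'\lesssim1$ on $[-1,\infty)$, we get $\LL\Psi(v-\underline u)\ge-C\Theta$. Therefore
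\[
\Psi(v(t+s)-\underline u)\ge e^{s\Delta}\Psi(v(t)-\underline u)-C\Theta\lambda^2\ge P_sf(t)-C\delta\,\mathsf e.
\]
We used that $\Psi(v(t)-\underline u)$ is nonnegative and equals $f(t)$ on $B_{2\varrho}(x_1)$, and that $\lambda^2\le Z\lambda^\beta$. As $\Psi$ is Lipschitz on $[-1,\infty)$, this proves \eqref{eq:onestep}. The same argument applies to $\Psi(\max_{Q_{4\varrho}}u-u)$.

\emph{Step 3: decay of the oscillation.} Let $t_-=t_*-4\varrho^2$. Exchanging the roles of the minimum and the maximum if necessary, we may assume that $u(t_-)\ge\underline u+\omega(4\varrho)/2$ on half of $B_\varrho(x_1)$. Starting from $t_-$, we reach any time in $Q_\varrho$ with $O(\varrho^2/\lambda^2)$ applications of \eqref{eq:onestep}. The errors add up, since $P_s$ is a positive contraction of $L^\infty$. For $s\in[3\varrho^2,4\varrho^2]$, the kernel of $P_s$ is at least $c\varrho^{-n}$ on $B_\varrho(x_1)^2$. Moreover $y\ge\Psi(y)\gtrsim\min(y,1/\sg')$ for $y\ge0$. Hence
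\begin{equation}\label{eq:decay}
\omega(\varrho)\le\omega(4\varrho)-c\min\big(\omega(4\varrho),1/\sg'\big)+C\delta(\varrho/\lambda)^2\mathsf e.
\end{equation}
Fix a small constant $\epsilon_1>0$, and note that $1/\sg'\ge1/(1+\sg)$. There is a constant $\Lambda\ge40$ such that, if $\Lambda\le\varrho/\lambda\le q^{\beta/4}$ and $q\ge C\Theta^{2\Gamma/\beta}$, the last term of \eqref{eq:decay} is at most $\frac c2\min(\epsilon_1\delta,1/\sg')$. In this range, dividing $\varrho$ by $4$ lowers the oscillation by $\frac c2\min(\omega,1/\sg')$, until it falls below $\epsilon_1\delta$. Starting from $\omega\le M$, this takes at most
\[
J\lesssim1+\sg'M+\log_+\big(M/(\epsilon_1\delta)\big)\lesssim\log\Theta
\]
steps. Our hypothesis on $q$ ensures $4^J\Lambda\le q^{\beta/4}$. Thus $\omega(\Lambda\lambda)\le\epsilon_1\delta$, and $Q_{\Lambda\lambda}$ contains $B(z_1,20\lambda)$.

\emph{Step 4: contradiction.} Let $\zeta$ be a cutoff equal to one on $B(z_1,10\lambda)$ and supported in $B(z_1,15\lambda)$. Apply Lemma~\ref{lem:schauder} to $\zeta(u-u(z_1))$ on the slab $|t-t_1|\le(16\lambda)^2$, using \eqref{eq:force}, \eqref{eq:cutoff} and \eqref{eq:picked}. We obtain
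\[
[u]_{10\lambda,B(z_1,10\lambda)}\le C\big(\epsilon_1\delta+\delta^2+Z\lambda^\beta\big),
\]
where $C$ does not depend on $\epsilon_1$ or $\delta_*$. If these two constants are small and $q$ is large, the right side is at most $\delta$. Then $\ell(z_1)\ge10\lambda=2\ell(z_1)$, which is absurd.
\end{proof}

\begin{corollary}\label{cor:holder}
Let $M\ge1$, and let $u$ be a solution on $[0,T+1]\times B_4(x_0)$ with oscillation at most $M$ and with $|u(0,x)-u(0,y)|\le M|x-y|^\eta$. Let $Z=Z(\mu_0,[0,T+1]\times B_7(x_0))$. Then
\[
[u]_{1,[0,T]\times B_2(x_0)}\le C(M+Z)^Ce^{C\sg M}.
\]
\end{corollary}

\begin{proof}
For $x\in B_3(x_0)$, apply Lemma~\ref{lem:barrier} on $[0,t]\times B_1(x)$ with $\varphi(y)=u(0,y)\pm M|y-x|$ and $\lambda=\sqrt t$. It gives $|u(t,x)-u(0,x)|\lesssim(M+Z)t^{\eta/2}$ if $(M+Z)t^{\eta/2}$ is small enough. For the other values of $t$ we use the bound $M$. In all cases,
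\begin{equation}\label{eq:initial}
|u(t,x)-u(0,x)|\le\Lambda t^{\eta/2},\qquad\Lambda=CM(M+Z).
\end{equation}
Let $z=(t,x)\in(0,T]\times B_2(x_0)$ and $r=\mu_0\wedge(\sqrt t/4)$. By \eqref{eq:initial}, the oscillation of $u$ on $B(z,2r)$ is at most $\min(M,C\Lambda r^\eta)$. Proposition~\ref{prop:holder} then bounds the H\"older quotient of $z$ and $z'$ when $|z-z'|\le r$. When $|z-z'|>r$, it is $O(\Lambda)$ by \eqref{eq:initial} and the hypotheses.
\end{proof}

\section{Probabilistic analysis}\label{sec:proba}
This section proves Theorem~\ref{thm:sto}. We run the flow on the Wick diagrams of the force coefficients, which is a version of the cumulant analysis of \cite{Duc21,CF24}.

\subsection{Diagram analysis}\label{sec:diagrams}
Let $\|C\|_\gamma$ be the best constant in \eqref{eq:cov} for a distribution $C$, with $\gamma$ in place of $\alpha$ and $N_0+2$ in place of $N_0$. Since $a_0<1$ and $a_1<n$, for every fixed $A$,
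\begin{equation}\label{eq:average}
\mu^{-n-2}\int_{B(z,A\mu)}\sw(z'/\nu)\,\dd z'\lesssim(\nu/\mu)^\sigma\sw(z/\mu)\le\sw(z/\nu)\qquad(\nu\le\mu).
\end{equation}
Let $C_{\eps,\eps'}=\sC*\rho_\eps*\rho_{\eps'}(-\,\cdot)$, $\bar\eps=\eps\vee\eps'$ and $\beta'=(\alpha+\beta)/2$. Then
\begin{equation}\label{eq:mollified}
\|C_{\eps,\eps'}\|_\alpha\lesssim1,\qquad\|C_{\eps,\eps'}-\sC\|_{\beta'}\lesssim\bar\eps^{\,\alpha-\beta}.
\end{equation}
Indeed, at scales $\mu\ge\bar\eps$ we move the mollifiers onto the test function, which changes it by a relative amount $O(\bar\eps/\mu)$. At scales $\mu<\bar\eps$ we average \eqref{eq:cov} over translations using \eqref{eq:average}, and note that $\mu^{2\alpha}\le\mu^{2\beta'}\bar\eps^{\,\alpha-\beta}$. This also works for two different mollifiers.

\begin{definition}
A \emph{diagram} $\GG$ is a forest $\tau_1,\dots,\tau_s$ with at most $2\Gamma$ vertices, together with a perfect matching of its noises. Each pair $\pi=\{v,v'\}$ carries a smooth function $C_\pi(z_v-z_{v'})$ and an exponent $\gamma_\pi\in\{\beta',\alpha\}$. We require $\gamma_\pi=\beta'$ if $v$ and $v'$ lie in the same tree. Connectedness refers to both edges and pairs. The degree is
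\[
\deg\GG=\sum_\pi2\gamma_\pi+\sum_{i\le s}(p_{\tau_i}-2).
\]
\end{definition}

We define amplitudes $A^\GG_\mu$, which are distributions in the vertex variables. We let $A_0^\GG$ be the tensor product over the connected components of $\GG$. On a connected diagram it equals $1$ for a single drift, and $C_\pi$ for two matched noises without edges. For a single tree with at least one edge it has the form \eqref{eq:init}, with constants $c^{\GG,l}$. In all other cases it is $0$. We then define $A^\GG_\mu$ from the $A_0^{\GG\setminus E}$ as in \eqref{eq:explicit}. It is again multiplicative over components, and
\begin{equation}\label{eq:flowA}
\partial_\mu A_\mu^\GG=\sum_{e=(v,v')}\nabla_e\dot K_\mu(z_v-z_{v'})\,A_\mu^{\GG\setminus e}.
\end{equation}
For a single tree, translation invariance gives $\langle A^\GG_\mu,\phi(z_o)X^l\rangle=\mathsf a_l(\mu)\int\phi$, and $\mathsf a_l(0)=c^{\GG,l}$ for relevant $l$. By induction on the number of edges, we choose $c^{\GG,l}$ so that $\mathsf a_l(1)=0$ for every relevant $l$. The amplitudes are then multilinear in the $C_\pi$. Finally, we define
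\[
c_\eps^{\tau,l}=\sum_{\text{matchings $\GG$ of }\tau}c^{\GG,l},\qquad\text{with all }C_\pi=C_{\eps,\eps}.
\]

By \eqref{eq:explicit} and Wick's formula,
\begin{equation}\label{eq:wick}
\E\big[\xi_\mu^{\tau_1}\otimes\dots\otimes\xi_\mu^{\tau_s}\big]=\sum_{\text{matchings }\GG}A^\GG_\mu
\end{equation}
on test functions whose roots lie within distance $O(\mu)$ of each other. Here $\mu,\eps\le\mu_0$, and $\mu_0$ is so small that only the region where $\Cov=\sC$ matters. The trees may be built from different regularizations, in which case each $C_\pi$ is the corresponding $C_{\eps,\eps'}$.

\begin{lemma}\label{lem:diagram}
Let $\GG$ be a connected diagram with $s$ trees. There is $N'$ such that, for $\mu\le1$ and for every $\Phi$ supported where the $i$-th root lies in $B(y_i,\mu)$ for each $i$,
\begin{equation}\label{eq:diagram}
|\langle A_\mu^\GG,\Phi\rangle|\lesssim\mu^{s(n+2)+\deg\GG}\ \mathsf W_\mu(y)\ \|\Phi\|_{N',\mu}\prod_\pi\|C_\pi\|_{\gamma_\pi}.
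\end{equation}
Here $\mathsf W_\mu(y)$ is the sum, over the spanning trees on $\{1,\dots,s\}$, of the product of $\sw((y_i-y_j)/\mu)$ over their edges $\{i,j\}$.
\end{lemma}

\begin{proof}
We normalize the norms on the right to be one, and argue by induction on the number of edges. The order $N'$ may increase at each step. Without edges, $\GG$ is a single drift or a matched pair, and the bound is immediate.

Consider a term of \eqref{eq:flowA} at scale $\nu$, tested against a function at scale $\nu$. The diagram $\GG\setminus e$ has $s+1$ trees and degree $\deg\GG+|e|-2$. Its new root lies within $O(\nu)$ of one of the old roots. The kernel $\nabla_e\dot K_\nu$ has size $\nu^{-n-1-|e|}$ in the norms $\|\cdot\|_{N',\nu}$. We apply the induction hypothesis to the one or two components of $\GG\setminus e$. After identifying the new root with that old root, the resulting spanning trees form a connected graph on $\{1,\dots,s\}$. Since $\sw\le1$, we may keep only a spanning tree of this graph. So $\partial_\nu A^\GG_\nu$ satisfies \eqref{eq:diagram} at scale $\nu$, with an extra factor $\nu^{-1}$.

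Now let $\Phi$ be a test function at a scale $\mu\ge\nu$. We use a partition of unity at scale $\nu$ in each root, and apply \eqref{eq:average} to the leaves of each spanning tree in turn. This gives
\begin{equation}\label{eq:dA}
|\langle\partial_\nu A^\GG_\nu,\Phi\rangle|\lesssim\mu^{s(n+2)}\,\nu^{\deg\GG-1}(\nu/\mu)^{(s-1)\sigma}\,\mathsf W_\mu(y).
\end{equation}

\emph{Several trees.} If $s\ge2$ and $\GG$ has an edge, then $A_0^\GG=0$. We can integrate \eqref{eq:dA} from $0$ to $\mu$ provided that $\deg\GG+(s-1)\sigma>0$. By connectedness, the number $m$ of noises is at least $2(s-1)$. We check the inequality using \eqref{eq:beta}.
\begin{itemize}
\item If $s\ge3$, its left side is at least $(s-1)(2\beta+\sigma-2)-2>0$.
\item If $s=2$ and $m\ge4$, it is at least $4\beta+\sigma-4>0$.
\item If $s=m=2$, each tree has one noise. A tree with an edge then has $p_\tau\ge1$ by \eqref{eq:count}, so the left side is at least $2\beta+\sigma-3>0$.
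\end{itemize}

\emph{One tree.} If $s=1$, then $\deg\GG=\beta'm_\tau+p_\tau-2$. By \eqref{eq:beta}, $\deg\GG+|l|$ is negative for relevant $l$ and positive otherwise. If no $l$ is relevant, then $A_0^\GG=0$ and we integrate \eqref{eq:dA} as before. Otherwise, let $\ell\in\{1,2\}$ be the least integer with $\deg\GG+\ell>0$, and write
\[
\Phi=\sum_{l\text{ relevant}}X^l\,\partial^l\Phi(z_o,\dots,z_o)+\Phi'.
\]
On the support of $A_\nu^\GG$, the monomial $X^l$ has size $\nu^{|l|}$, so $|\mathsf a_l'(\nu)|\lesssim\nu^{\deg\GG+|l|-1}$. Integrating from $\mu$ to $1$ gives $|\mathsf a_l(\mu)|\lesssim\mu^{\deg\GG+|l|}$. The polynomial terms therefore satisfy \eqref{eq:diagram}.

The remainder $\Phi'$ is annihilated by $A_0^\GG$. By Taylor's formula, it is $O((\nu/\mu)^\ell)$ in the norms at scale $\nu$ near the support of $A_\nu^\GG$, at the cost of two derivatives of $\Phi$. So \eqref{eq:dA} holds for $\Phi'$ with this extra factor, and it can be integrated from $0$ to $\mu$.
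\end{proof}

\subsection{Kolmogorov argument}
\begin{proof}[Proof of Theorem~\ref{thm:sto}]
For $m_\tau=0$ the claim is Lemma~\ref{lem:diagram}. Let $m=m_\tau\ge1$ and $p=p_\tau$. Let $\Phi$ be a test function at scale $\mu$, and let $Y_j$ be the component of $Y=\mu^{-n-2}\langle\xi^\tau_\mu,\Phi\rangle$ in the $j$-th Wiener chaos, $j\le m$.

Then $\E Y_j^2$ is the contribution to \eqref{eq:wick} of the matchings with exactly $j$ pairs between the two copies of $\tau$. To see this, build the second copy from $r\xi+\sqrt{1-r^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$, and compare the coefficients of $r^j$. Give these $j$ pairs the exponent $\alpha$, and the others the exponent $\beta'$. Lemma~\ref{lem:diagram} and \eqref{eq:mollified} give
\[
\|Y_j\|_{L^2}\lesssim\mu^{p-2+j\alpha+(m-j)\beta'}\|\Phi\|_{N',\mu}.
\]
Hypercontractivity \cite[Chapter~5]{Jan97} states that $\|Y_j\|_{L^q}\le q^{j/2}\|Y_j\|_{L^2}$ for $q\ge2$. Hence
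\[
\|Y\|_{L^q}\lesssim\mu^{p-2}\big(\sqrt q\,\mu^\alpha+\mu^{\beta'}\big)^m\|\Phi\|_{N',\mu}.
\]

To take the supremum over $\Phi$, localize all variables to a box of parabolic size $O(\mu)$ and expand $\Phi$ in a Fourier series on this box. If $N$ is large compared with $N'$, the decay of the coefficients makes the series summable. Thus
\begin{equation}\label{eq:moment}
\big\|\,\|\xi^\tau_\mu\|_{\mu,z}\big\|_{L^q}\lesssim\mu^{p-2}\big(\sqrt q\,\mu^\alpha+\mu^{\beta'}\big)^m.
\end{equation}
By \eqref{eq:flow}, the same argument with four trees gives \eqref{eq:moment} for $\mu\,\partial_\mu\xi^\tau_\mu$. Integrating this derivative, we get \eqref{eq:moment} for the supremum of $\|\xi^\tau_\nu\|_{\nu,z'}$ over $\nu\in[\mu/2,\mu]$ and $z'\in B(z,\mu)$.

Cover $B(z,\lambda)$ by $O((\lambda/\mu)^{n+2})$ such balls for each $\mu=2^{-i}\lambda$. For $q\ge2(n+2)/(\beta'-\beta)$ the sum over $i$ converges, and
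\[
\|\lambda^\beta Z(\lambda,B(z,\lambda))\|_{L^q}\lesssim\sqrt q\,\lambda^\alpha+\lambda^\beta.
\]
Markov's inequality with $q$ proportional to $y^2\lambda^{-2\alpha}$ gives \eqref{eq:Ztail}.

For the difference of two families, give all pairs the exponent $\beta'$. By multilinearity and \eqref{eq:mollified}, the second moments gain a factor $\bar\eps^{\,\alpha-\beta}$. The same argument, with a fixed large $q$, gives the bound on $V$ with $\kappa=(\alpha-\beta)/2$.
\end{proof}

\section{Construction of the solution on the whole space}
\subsection{Growth at infinity}
\begin{proposition}\label{prop:growth}
Fix an integer $T\ge1$. For $x_0\in\R^n$ and $M\ge M_0$, the following holds outside an event of probability at most $\mathsf p(M)$. Every subquadratic solution $u$ with
\[
|u(0,x)-u(0,x_0)|\le M+\sqrt M\,|x-x_0|\qquad(x\in\R^n)
\]
satisfies $|u(t,x)-u(0,x_0)|\le CM$ for $t\le T$ and $|x-x_0|\le\sqrt M$. One may take
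\begin{enumerate}
\item[(i)] $\mathsf p(M)=Ce^{-cM^\beta}$ in general;
\item[(ii)] $\mathsf p(M)=Ce^{-cM^{1+\alpha}}+Ce^{-c\eps^{-2\alpha}}$ if $\xi$ is white in time;
\item[(iii)] $\mathsf p(M)=Ce^{-cM^2}$ if all the constants are allowed to depend on $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
By stationarity we take $x_0=0$. Let $\bar u=u-u(0,0)$ and $Z_R=Z(\mu_0,[0,T]\times B_{R+3})$. By \eqref{eq:Ztail},
\begin{equation}\label{eq:ZR}
\PP(Z_R>y)\le CR^ne^{-cy^2}\qquad(R\ge1).
\end{equation}
Given $L$ and $R$, call an interval $I$ of length $\lambda^2\le\mu_0^2$ \emph{good} if
\[
L\lambda+Z(\lambda,I\times B_{R+3})\lambda^\beta\le\delta_1,
\]
and \emph{bad} otherwise. Let $\NN(L,R)$ be the least number of good intervals in a partition of $[0,T]$. Using intervals of equal length shows that
\begin{equation}\label{eq:Ncrude}
\NN(L,R)\lesssim L^2+Z_R^{2/\beta}.
\end{equation}
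Suppose that $\varphi$ is $L$-Lipschitz and $|\bar u|\le\varphi$ on the parabolic boundary of $[0,T]\times B_R$. Apply Lemma~\ref{lem:barrier} on each interval of the partition, raising the barrier by $2C_1\delta_1$ each time. This gives
\begin{equation}\label{eq:iterate}
|\bar u|\le\varphi+C\NN(L,R)\qquad\text{on }[0,T]\times B_R.
\end{equation}

\emph{Step 1: the far field.} Let $R=M^{2/\beta}$. By \eqref{eq:ZR}, outside an event of probability $Ce^{-cM^2}$, we have $Z_{2r}^{2/\beta}\le r$ for all $r\in\{R,2R,4R,\dots\}$. Let $U(r)=\sup_{[0,T]\times B_r}|\bar u|$. Use \eqref{eq:iterate} and \eqref{eq:Ncrude} on $B_{2r}$, with
\[
\varphi(x)=M+\sqrt M|x|+U(2r)\,(|x|-r)_+/r.
\]
We get $U(r)\le C_2(\sqrt M\,r+U(2r)^2/r^2)$, with $C_2\ge1$. So $q(r)=U(r)/r^2$ satisfies
\[
q(r)\le C_2\sqrt M/r+16C_2\,q(2r)^2.
\]
For large $M_0$ the first term is at most $1/(64C_2)$. The bound $q\le1/(32C_2)$ then passes from $2r$ to $r$. It holds for large $r$ because $u$ is subquadratic, so it holds for all our $r$. Thus $q(r)\le C_2\sqrt M/r+q(2r)/2$, and iteration gives $U(R)\le LR$ with $L=2C_2\sqrt M$. Consequently,
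\begin{equation}\label{eq:cone}
|\bar u|\le M+L|x|\qquad\text{on the parabolic boundary of }[0,T]\times B_R.
\end{equation}

\emph{Step 2: cases (i) and (iii).} By \eqref{eq:iterate} and \eqref{eq:cone}, it suffices in cases (i) and (ii) to show that $\NN(L,R)\lesssim M$. Case (i) follows from \eqref{eq:Ncrude} and \eqref{eq:ZR} with $y=M^{\beta/2}$. In case (iii), the functions
\[
u(0,0)\pm\Big(M+L\sqrt{1+|x|^2}+C_\eps t\big(L^2+\sup\nolimits_{[0,T]\times B_R}|\xi_\eps|\big)\Big)
\]
are a supersolution and a subsolution. The supremum of the smooth stationary Gaussian field $\xi_\eps$ exceeds $M$ with probability at most $C_\eps R^ne^{-c_\eps M^2}$. So the comparison principle gives the claim.

\emph{Step 3: case (ii).} Divide $[0,T]$ into $T4^j$ intervals of length $4^{-j}$, and let $\NN_j$ be the number of bad ones. Let $j_0$ be the least integer with $L2^{-j_0}\le\delta_1/2$, so that $4^{j_0}$ is comparable to $M$. Start from generation $j_0$ and repeatedly split each bad interval into four. The process stops because $Z_R<\infty$, and it shows that
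\[
\NN(L,R)\le T4^{j_0}+3\sum_{j\ge j_0}\NN_j.
\]
By \eqref{eq:Ztail}, an interval of generation $j\ge j_0$ is bad with probability at most $C(R2^j)^n\exp(-c4^{j\alpha})$. Since $R$ is a power of $M$ and $M\ge M_0$, this is at most $(T4^j)^{-1}\exp(-c'4^{j\alpha})$. In particular, outside an event of probability $C\exp(-c\eps^{-2\alpha})$, there is no bad interval in any generation $j\ge j_0$ with $2^{-j}<\eps$.

Now let $2^{-j}\ge\eps$. Whether an interval $I$ of generation $j$ is bad depends only on the noise at times within $C4^{-j}$ of $I$. Put $y_j=M2^{-(j-j_0)\alpha}$. If $\NN_j\ge y_j$, we can select $k=\lceil y_j/C'\rceil\ge1$ bad intervals for which these time windows are disjoint. Independence and a union bound over the selection give
\[
\PP(\NN_j\ge y_j)\le\exp(-c'k4^{j\alpha})\le\exp\big(-cM^{1+\alpha}2^{(j-j_0)\alpha}\big).
\]
The sum of these probabilities is at most $Ce^{-cM^{1+\alpha}}$, and $\sum_jy_j\lesssim M$. This proves (ii).
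\end{proof}

\subsection{Convergence of the solution}\label{sec:convergence}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
Fix an integer $T\ge1$.

\emph{Existence for fixed $\eps$.} Take cutoffs $\chi_k$ equal to one on $B_k$. Approximate $\varpi_\eps$ locally uniformly by $C_b^\infty$ functions, with uniform local H\"older bounds and uniform linear growth. Let $u_k$ be the corresponding solutions given by Lemma~\ref{lem:classical}. Their nonlinearities are bounded by $C_\eps(1+|\xi_\eps|+|\nabla u|^2)$, and almost surely $|\xi_\eps(t,x)|\lesssim1+|x|$ for $t\le T+1$. So for a large random $A$, the functions $\pm(1+t)(A+(1+|x|^2)^{3/4})$ are a supersolution and a subsolution up to time $T+1$, and they bound all the $u_k$. By Corollary~\ref{cor:holder} and Lemma~\ref{lem:classical}, a subsequence converges to a subquadratic solution of \eqref{eq:reg}.

\emph{The main estimate.} For a large integer $R$, choose $M=M(R)$ in one of the following ways.
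\begin{enumerate}
\item[(a)] For fixed $\eps$, take $M=M_{2R}+(\log R)^{2/3}$ and use case (iii) of Proposition~\ref{prop:growth}.
\item[(b)] If $\xi$ is white in time, take $M=M_{2R}+(\log R)^\gamma$ with $\frac1{1+\alpha}<\gamma<1$, and use (ii).
\item[(c)] If $g=0$, take $M=M_{2R}+(\log R)^{2/\beta}$ and use (i).
\item[(d)] In the periodic case, take $M=M_{2R}+(\log R)^{1/2}$ and use (i).
\end{enumerate}
In every case $M^Ce^{C\sg M}=R^{o(1)}$ for each fixed $C$. Let $\Omega^R_\eps$ be the event on which $Z(\mu_0,[0,T+1]\times B_{2R})\le\log R$, and on which the conclusion of Proposition~\ref{prop:growth}, with horizon $T+1$, holds at every $x_0\in\Z^n\cap B_{2R}$. In case (d) we only require it at $x_0=0$. This suffices, because the solution is periodic by the uniqueness proved below using (a). A union bound gives
\begin{equation}\label{eq:likely}
\lim_{R\to\infty}\limsup_{\eps\downarrow0}\PP\big((\Omega_\eps^R)^c\big)=0
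\end{equation}
in cases (b)--(d). In case (a), $\PP((\Omega_\eps^R)^c)\to0$ as $R\to\infty$.

On $\Omega_\eps^R$, every subquadratic solution $u$ of \eqref{eq:reg} satisfies $|u-\varpi_\eps|\lesssim M$ on $[0,T+1]\times B_{R+4}$. By Assumption~\ref{ass:data} and Corollary~\ref{cor:holder},
\begin{equation}\label{eq:LambdaR}
[u]_{1,[0,T]\times B_R}\le\Lambda_R:=C(M+\log R)^Ce^{C\sg M}=R^{o(1)}.
\end{equation}
Let $\lambda=c(\Lambda_R+\log R)^{-1/\eta}$, with $c$ small. This scale is deterministic, and $\lambda^{-1}=R^{o(1)}$. Let $u$ and $\tilde u$ be subquadratic solutions with parameters $\eps$ and $\eps'$. On $\Omega^R_\eps\cap\Omega^R_{\eps'}$, Lemma~\ref{lem:stability} applies on $[0,T]\times B_R$ and gives
\begin{equation}\label{eq:final}
\sup_{[0,T]\times B_{R/2}}|u-\tilde u|\le C_R\Big(\|\varpi_\eps-\varpi_{\eps'}\|_{L^\infty(B_R)}+V(\mu_0,[0,T]\times B_R)\Big)+CM\exp\Big(\frac C{\lambda^2}-\frac{cR}\lambda\Big).
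\end{equation}
The last term tends to $0$ as $R\to\infty$, since $\lambda^{-1}=R^{o(1)}$.

\emph{Uniqueness for fixed $\eps$.} Take $\eps'=\eps$ and the choice (a). Almost surely $\Omega_\eps^R$ occurs for infinitely many $R$, and then only the last term of \eqref{eq:final} is present. So $u=\tilde u$. It follows that the whole sequence $u_k$ converges, and that $\psi_\eps$ is measurable and defined for all times.

\emph{Convergence.} In \eqref{eq:final}, let first $\eps,\eps'\downarrow0$ and then $R\to\infty$. By \eqref{eq:likely} and Theorem~\ref{thm:sto}, $(\psi_\eps)$ is Cauchy in probability for local uniform convergence. The same estimate compares two mollifiers, or two approximations of $\varpi$, so the limit depends on neither.

Next fix $R$ and let $w=\psi_\eps-\psi_{\eps'}$. On $\Omega^R_\eps\cap\Omega^R_{\eps'}$, the bound \eqref{eq:LambdaR} allows us to use \eqref{eq:forcediff} at all scales below $\lambda$. Lemma~\ref{lem:schauder} and \eqref{eq:cutoff}, with a spatial cutoff, then give
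\[
[w]_{1,[0,T]\times B_{R/2}}\le C_R\Big(\|\varpi_\eps-\varpi_{\eps'}\|_{C^\eta(B_R)}+\|w\|_{L^\infty([0,T]\times B_R)}+V(\mu_0,[0,T]\times B_R)\Big).
\]
The right side tends to $0$ in probability. With \eqref{eq:likely}, this proves convergence in $C^\eta$ on compact sets.

\emph{Tails.} For $M\ge M_0\vee M_R$, the bound \eqref{eq:tail} follows by letting $\eps\downarrow0$ in case (ii) of Proposition~\ref{prop:growth}. Smaller values of $M$ are covered by enlarging $C$.
\end{proof}

\appendix
\section{Parabolic estimates}\label{app}
\begin{lemma}\label{lem:classical}
Consider $\LL u=\mathcal F(z,u,\nabla u)$, where $\mathcal F$ is a polynomial of degree at most two in $\nabla u$, whose coefficients are smooth functions of $(z,u)$.
\begin{enumerate}
\item Let $u$ be a solution on a bounded cylinder, and $v$ a classical supersolution with bounded gradient. If $u\le v$ on the parabolic boundary, then $u\le v$. The analogous statement holds for subsolutions.
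\item If the coefficients are bounded with all their derivatives on $[t_0,t_1]\times\R^n\times\R$, then for $C_b^\infty$ initial data there is a unique solution in $C_b^\infty([t_0,t_1]\times\R^n)$.
\item A uniformly bounded family of solutions on a cylinder is bounded in every $C^k$ on compact subsets of the interior.
\end{enumerate}
\end{lemma}

\begin{proof}
At a positive maximum of $e^{-At}(u-v)$ the two gradients agree, so $\LL(u-v)\le C(u-v)$ there. This is impossible for $A>C$, which proves the first statement. The other two are the classical Cauchy theory and interior gradient estimate under quadratic growth \cite[Chapter~V, \S8 and \S3]{LSU68}, followed by Schauder estimates.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:schauder}]
Take a smooth partition of unity $\vartheta_j(s)=\vartheta(4^js)$, $j\in\Z$, on $(0,\infty)$, with $\operatorname{supp}\vartheta\subset[1/4,4]$. Put $\vartheta_{ij}=\vartheta_i$ for $i>j$ and $\vartheta_{jj}=\sum_{i\le j}\vartheta_i$. For $z=(t,x)$ and $i\ge j$, let $v_{ij}(z)$ be the pairing of $\LL w$ with the function
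\[
z'=(t',x')\longmapsto\vartheta_{ij}(t'-t_0)\,\vartheta_j(t-t')\,G(z-z').
\]
Duhamel's formula and the continuity of $w$ give $v=\sum_j\sum_{i\ge j}v_{ij}$.

This test function is supported in a time interval of length $O(4^{-i})$, at parabolic distance $\gtrsim2^{-i}$ from both ends of the slab. It is smooth at scale $2^{-i}$, and has the Gaussian envelope $2^{jn}\exp(-c4^j|x-x'|^2)$. A derivative $\partial^l$ in $z$ costs a factor $2^{j|l|}$. So a partition of unity at a scale comparable to $2^{-i}$ gives $|\partial^lv_{ij}|\lesssim A\,2^{j|l|}2^{-i\eta}$ for $|l|\le2$. Summing over $i\ge j$ and then over $j$,
\[
|v(z)-v(z')|\lesssim A\sum_{j\in\Z}2^{-j\eta}\min\big(1,2^j|z-z'|\big)\lesssim A|z-z'|^\eta.\qedhere
\]
\end{proof}

\end{document}
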